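\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\veps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Freezing of penetrable spheres into the triangular and face-centered cubic lattices in the van der Waals limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kirkwood--Monroe free energy of penetrable spheres, which governs the Strauss point process in the van der Waals limit, is studied in dimensions two and three. For every sufficiently large chemical potential, its minimizer is shown to be periodic and unique up to isometries. The lattice is triangular in the plane and face-centered cubic in space. As a consequence, every limit of the rescaled stationary Strauss processes is a random isometric copy of this crystal.
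\flushleft{{\bf MSC2020 subject classifications:} Primary 82B21, Secondary 60G55; 52C17; 82D25.}
\end{abstract}

\section{Introduction}
Let \(w\) be the indicator function of the open unit ball of \(\R^d\), and let \(\mu\in\R\). Our subject is the free energy
\begin{equation}\label{KM}
\cF(\rho)=\int\rho(\log\rho-1-\mu)\,dx+\frac12\iint w(x-y)\rho(x)\rho(y)\,dx\,dy
\end{equation}
of a density \(\rho\geq0\). This is the \emph{Kirkwood--Monroe functional} of \emph{penetrable spheres} at chemical potential \(\mu\). It describes the Gibbs point process with pair potential \(aw\) and activity \(e^\mu/a\) as \(a\downarrow0\). After a change of the unit of length, this is the van der Waals limit (see \cite{GP,GrK}).

In 1941, Kirkwood and Monroe \cite{KM} proposed to explain freezing by periodic solutions of an equation of the form
\begin{equation}\label{EL0}
\rho=\exp(\mu-w*\rho),
\end{equation}
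which is the Euler--Lagrange equation of \eqref{KM}. When the Fourier transform of the potential takes negative values, the constant solution is known to lose its minimality at high density \cite{Gates,GrK,CP}. Bifurcating solutions on a fixed torus are constructed in \cite{CGPS}, and the limit of infinite density is studied in \cite{Suto}. Calculations with trial states predict that penetrable spheres form a face-centered cubic (fcc) crystal with many particles on each site \cite{LWL}.

These results leave open whether the minimizers in infinite volume are periodic. This is the mean-field form of the crystallization conjecture \cite{BL}. Periodicity is proved in \cite{GLL} for a class of reflection positive mean-field functionals in one dimension, and we know of no proof for a functional of the form \eqref{KM} with a radial potential in higher dimensions. The theorems of \cite{Theil,FT} concern point particles at zero temperature, with a three-body term in dimension three. The recent proofs of phase transitions in the continuum \cite{HJLP,DR,BMP,OAI} treat other models and do not produce a Euclidean crystal.

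We settle the question for \eqref{KM} with \(d=2,3\) and all large \(\mu\). By Theorem \ref{main}, the free energy per unit volume has exactly one minimizer \(\rho_\mu\) up to isometries. It is periodic, with lattice
\begin{equation}
\Big(1+\frac{2+o(1)}{\mu}\Big)\cL\quad(\mu\to\infty),
\end{equation}
where \(\cL\) is the triangular or the fcc lattice with minimal distance one. No symmetry or period is imposed on the competitors. Corollary \ref{gibbs} transfers the result to the point process.

The starting point is an idea of Nakagawa \cite[Proposition 4.6 and Lemma 4.8]{Nak}, who used it for the density of states of random Schr\"odinger operators. For such potentials a cluster costs the square of its size, and the resulting quadratic problem is optimized by clusters placed on a packing. The same reduction is the Motzkin--Straus theorem \cite{MS} in graph theory, and it appears in \cite{ABJ} for the Gross--Pitaevskii energy in a bounded domain. We localize it by means of the Caro--Wei random ordering (see \cite{AS}) and combine it with Hales's local form of the Kepler conjecture \cite{Hales}. This identifies the leading order only. The fcc stacking is selected two orders later, by thin layers where neighboring clusters interact, and exact periodicity comes from the nondegeneracy of these layers. The bookkeeping by site energies and defects is in the spirit of \cite{Theil}.

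Section \ref{pre sec} collects the definitions and the facts on packings. Section \ref{layer sec} solves the limit problem for one layer. In Section \ref{main sec}, we state and prove the main results.

\section{Gibbs point processes and close packings}\label{pre sec}

Throughout, \(d\in\{2,3\}\), \(B(x,R)\) is an open ball, and \(\Lambda_L=(-L/2,L/2)^d\). Positive constants \(C,c\) depend only on \(d\), unless a subscript indicates otherwise.

\begin{definition}
Let \(a>0\), and let \(\pi_\Lambda\) be the law of the Poisson process of intensity \(e^\mu/a\) in \(\Lambda\). A point process \(\eta\) is a \emph{Strauss process} if, for every bounded Borel set \(\Lambda\), its conditional law in \(\Lambda\) given the outside is proportional to \(e^{-U_\Lambda}d\pi_\Lambda\). Here \(U_\Lambda\) is the sum of \(aw(x-y)\) over the pairs of points that meet \(\Lambda\).
\end{definition}

Stationary Strauss processes exist \cite{Der}. They are stochastically dominated by the Poisson process of intensity \(e^\mu/a\) \cite{GK}.

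\begin{definition}
A \emph{stationary density} is a measurable stationary random field \(\rho\geq0\) on \(\R^d\). Its \emph{mean free energy} is
\[
\bar\cF(\rho)=\E\big[\rho(0)(\log\rho(0)-1-\mu)+\tfrac12\rho(0)(w*\rho)(0)\big].
\]
A periodic function is regarded as a stationary density through a uniformly random translation.
\end{definition}

We write \(\M\nu\) for the mean mass per unit volume of a stationary random signed measure \(\nu\), and \(\M\sum_xA_x\) when \(\nu=\sum_xA_x\delta_x\). A \emph{transfer} is an expression \(\sum_yJ(x,y)\), where \(J\) is antisymmetric, bounded, translation covariant and of bounded range. By the mass transport principle, \(\M\sum_x\sum_yJ(x,y)=0\).

We put \(h(f|g)=f\log(f/g)-f+g\), so that \(h(f|g)\geq(\sqrt f-\sqrt g)^2\). If \(\bar\cF(\rho)<\infty\) and \(\hat\rho=e^{\mu-w*\rho}\), then the convexity of the entropy gives
\begin{equation}\label{descent}
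\bar\cF(\rho+t(\hat\rho-\rho))\leq\bar\cF(\rho)-t\,\E h(\rho(0)|\hat\rho(0))+O(t^2)\quad(t\downarrow0).
\end{equation}
Hence a minimizer solves \eqref{EL0}. The same holds for a minimizer among the functions with a given space group, which exists by the direct method.

A \emph{packing} is a set whose points are at mutual distance at least one. It is \emph{saturated} if no point can be added. A \emph{close packing} is a congruent copy of the triangular lattice \((d=2)\) or of a close-packed stacking of triangular layers \((d=3)\). Its volume per point is \(v=\sqrt3/2\) or \(1/\sqrt2\). Each point has \(k_d=6\) or \(12\) neighbors, and the unit vectors to them form its \emph{star}. For \(d=3\) this is the star of fcc or of the hexagonal close packing (hcp). We put \(F=d/k_d\) and use three standard facts.

\begin{description}
\item[(G1)] Every point of \(\R^d\) is within \(1/\sqrt2\) of a given close packing. Every vector makes an angle at most \(\pi/4\) with some member of a given star.
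\item[(G2)] The bonds of a close packing are the edges of a tiling by regular triangles, or by regular tetrahedra and octahedra with two of each around every bond. The tiles are infinitesimally rigid and are glued along facets. Hence, for a small perturbation of a close packing, the positions in a ball are, up to an isometry, a smooth function of the bond lengths in a ball whose radius is larger by three.
\item[(G3)] For a star \(\{e\}\) and \(s\in\R^{k_d}\), let \(K(s)=\{z\mid z\cdot e\leq s_e\text{ for all }e\}\) and \(K=K(1,\ldots,1)\). Then \(K\) has barycenter \(0\) and volume \(2^dv\), and each facet has area \(F|K|\).
\end{description}

By \textbf{(G3)} and Minkowski's first inequality \cite{Sch}, \(|K(s)|\leq|K|\bar s^{\,d}\) whenever \(|K(s)|>0\), where \(\bar s\) is the mean of the \(s_e\). Therefore
\begin{equation}\label{mink}
G(s):=-\log\frac{|K(s)|}{|K|}+F\sum_e(s_e-1)\geq d(\bar s-1-\log\bar s)\geq0.
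\end{equation}
By the case of equality, \(G(s)=0\) only if \(s_e=1+z_0\cdot e\) for some \(z_0\in\R^d\).

For a packing \(X\), let \(\Omega_x\) be the Voronoi cell of \(x\in X\). Let \(\Delta_R(X,q)\) be the infimum, capped at one, of the numbers \(t\) for which there is a close packing \(Y\) such that every point of \(X\) or \(Y\) in \(B(q,R)\) is within \(t\) of the other set. The next proposition restates the theorems of Fejes T\'oth and Hales.

\begin{proposition}\label{kepler}
There is \(R_0\) such that every saturated packing \(X\) carries a transfer \(j\) of range \(R_0\) with
\[
|j(x,y)|\leq C\Delta_{R_0}(X,x),\qquad D(x):=|\Omega_x|-v+\sum_yj(x,y)\geq0.
\]
If \(X_n\) are saturated packings and \(D\to0\) uniformly on bounded sets, then every local limit of \(X_n\) is a close packing.
\end{proposition}

\begin{proof}
For \(d=2\) we take \(j=0\), since \(|\Omega_x|\geq v\) with equality only for the regular hexagon \cite{Fejes}.

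For \(d=3\) we scale the minimal distance to two and use the notation of \cite[Sections 1--3]{FH}. There, space is cut into \(V\)-cells and the simplices of the \(Q\)-system. The score of \(x\) equals \(16\pi/3-4\delta_{oct}\tilde v(x)\), where \(\tilde v(x)\) is the volume of the \(V\)-cell of \(x\) plus the share
\[
\big(\operatorname{sol}(Q,x)/3-\sigma(Q,x)/4\big)/\delta_{oct}
\]
of every simplex \(Q\) at \(x\). The shares of \(Q\) add up to \(|Q|\) by \cite[(3.9)]{FH}. Hales proved that the score is continuous on the compact space of decomposition stars, that \(\tilde v(x)\geq4\sqrt2\), and that equality forces \(x\) to have twelve neighbors at the minimal distance in the fcc or hcp arrangement \cite[Lemma 5.9, Theorem 6.1, Corollary 6.3]{Hales}. A packing in which every point has this property is a close packing \cite[Section 1.3]{Hales2}.

Each piece of space is thus shared among boundedly many points in two ways, by the above rule and by the Voronoi cells. If there are \(n\) such points and \(d_x\) is the difference of the two shares of \(x\), we let the piece contribute \((d_x-d_y)/n\) to \(j(x,y)\). Then \(D=\tilde v-4\sqrt2\), and only the bound on \(j\) for small \(\Delta=\Delta_{R_0}(X,x)\) remains.

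Where \(X\) is sufficiently near a close packing, we use the nearly regular tiles as the pieces. It suffices to see that both rules divide a tile among its own vertices, equally up to \(O(\Delta)\). This is clear for the Voronoi cells, and hence for an octahedron covered by \(V\)-cells. For a tetrahedron, \(\sigma\) is the compression, which is symmetric and analytic in the edge lengths. For an octahedron cut into four quarters, the context is \((4,0)\), so \(\sigma(Q,x)\) is an average of the numbers \(\operatorname{vor}(Q,x')\), \(x'\in Q\). These are analytic in the edge lengths and vanish for a quarter of the regular octahedron, by the definition of \(\delta_{oct}\).
\end{proof}

\section{Contact layers}\label{layer sec}

Let \(\alpha_0=1/|K|\), and let \(\Sigma\subset e^\perp\) be the projection of the facet of \(K\) with normal \(e\). Then \(\alpha_0|\Sigma|=F\). For \(d=3\), the fcc star gives twelve rhombi, and the hcp star gives six rhombi and six trapezoids. On \(\R\times\Sigma\) we define the kernel
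\[
k(t,\xi;t',\xi')=1\{t+t'>\tfrac12|\xi-\xi'|^2\},
\]
and we use the same letter for its integral operator. Two neighboring clusters will be described by a pair \((\psi_1,\psi_2)\) satisfying the following condition.

\begin{description}
\item[(L)] We have \(\psi_1=\alpha_0e^{-k\psi_2}\) and \(\psi_2=\alpha_0e^{-k\psi_1}\). Moreover,
\[
|\psi_i-\alpha_01_{\{t<0\}}|\leq Ce^{-c|t|},\qquad\int_{t>|\xi|^2}\psi_1=\int_{t>|\xi|^2}\psi_2.
\]
\end{description}

Such a pair is produced in Lemma \ref{profile}. For \(T_1,T_2\in L^2((0,\alpha_0)\times\Sigma)\), we put
\[
\mathcal J(T_1,T_2)=\int(T_1+T_2)\log\frac{\alpha}{\alpha_0}+\frac12\iint\big(T_1(\alpha,\xi)+T_2(\alpha',\xi')-\tfrac12|\xi-\xi'|^2\big)_+^2
\]
and \(\tau(\Sigma)=\inf\mathcal J\). This convex functional is the dual functional of quadratically regularized optimal transport \cite{LMM}. The use of level sets to make a problem for monotone profiles convex is borrowed from \cite{AB}.

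\begin{theorem}\label{layer}
The following hold.
\begin{description}
\item[(a)] At most one pair satisfies \textbf{(L)}. For this pair, \(\psi_1=\psi_2=:\psi\) and
\[
\tau(\Sigma)=-2\int(\psi-\alpha_01_{\{t<0\}})-\int\psi\,k\psi.
\]
\item[(b)] There is \(c_1\in(0,1)\) such that for all \(g_1,g_2\in L^2(\R\times\Sigma)\),
\[
\int\sqrt\psi g_1\,k(\sqrt\psi g_2)\geq-\frac{1-c_1}{2}\big(\|g_1\|^2+\|g_2\|^2\big)-C\Big(\int_{t>|\xi|^2}\sqrt\psi(g_1-g_2)\Big)^2.
\]
\item[(c)] For \(d=3\), \(\tau(\mathrm{trapezoid})-\tau(\mathrm{rhombus})\geq\frac1{972}-\frac5{9216}>0\).
\end{description}
\end{theorem}

\begin{proof}
(a) The function \(\psi_i\) is continuous and strictly decreasing in \(t\). Its inverse \(T_i(\alpha,\xi)\) has at most logarithmic singularities, so it is in \(L^2\). With \(S=T_1+T_2-|\xi-\xi'|^2/2\), the first equation of \textbf{(L)} reads \(\log(\alpha_0/\alpha)=\int S_+\,d\alpha'd\xi'\), and the second is analogous. Thus \((T_1,T_2)\) is a critical point of \(\mathcal J\), and hence a minimizer.

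For a second pair, these equations give \(\iint(S_+-\tilde S_+)(S-\tilde S)=0\). So \(S=\tilde S\) wherever \(S>0\). Since \(T_i\to\infty\) as \(\alpha\downarrow0\), it follows that \(T_1-\tilde T_1\) and \(\tilde T_2-T_2\) equal the same constant. The last condition in \textbf{(L)} makes this constant zero. Exchanging \(\psi_1\) and \(\psi_2\) shows that they coincide. By Fubini's theorem,
\[
\mathcal J(T_1,T_2)=2\int\Big(\psi\log\frac\psi{\alpha_0}-\psi+\alpha_01_{\{t<0\}}\Big)+\int\psi\,k\psi,
\]
which is the stated value.

(b) The operator \(A=\sqrt\psi\,k\sqrt\psi\) is symmetric and Hilbert--Schmidt, and \(A^2\) has a strictly positive kernel. Differentiating \(\psi=\alpha_0e^{-k\psi}\) in \(t\), we see that \(g_0=-\partial_t\psi/\sqrt\psi\) is a positive \(L^2\) function with \(Ag_0=g_0\). By the Perron--Frobenius theorem, \(A\) has norm less than one on \(g_0^\perp\). Hence
\[
\|g_1\|^2+\|g_2\|^2+2\langle g_1,Ag_2\rangle\geq c\,\dist\big((g_1,g_2),\R(g_0,-g_0)\big)^2.
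\]
The linear form in (b) is bounded and does not vanish at \((g_0,-g_0)\), which proves (b).

(c) Let \(\xi,\xi'\) be independent and uniform on \(\Sigma\), with mean \(\bar\xi\). We put \(\operatorname{Var}\Sigma=\E|\xi-\bar\xi|^2\) and \(U=(\xi-\bar\xi)\cdot(\xi'-\bar\xi)\). Replacing \(T_i\) by \(T_i+|\xi-\bar\xi|^2/2\) turns \(\mathcal J\) into \(\mathcal J'-F\operatorname{Var}\Sigma\), where \(\mathcal J'\) has \(+U\) in place of \(-|\xi-\xi'|^2/2\).

Let \(\tau_0\) be the minimum of \(\mathcal J'\) with \(U\) deleted, over functions of \(\alpha\) alone. It depends only on \(|\Sigma|\), and it is attained at the critical point
\[
T_0(\alpha)=F^{-1}\log\frac{\alpha_0-\alpha}{\alpha}.
\]
Jensen's inequality in \(\xi,\xi'\) gives \(\mathcal J'\geq\tau_0\). For the rhombus and uniform \(\alpha,\alpha'\), the variables \(S_0=T_0(\alpha)+T_0(\alpha')\) and \(U\) are independent and symmetric. So \(\E(S_0+U)_+^2=\E(S_0)_+^2+\frac12\E U^2\), that is, \(\mathcal J'(T_0,T_0)=\tau_0+\frac14F^2\E U^2\).

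The rhombus has diagonals \(2\) and \(\sqrt2\), so its covariance matrix has eigenvalues \(1/6\) and \(1/12\). Thus \(\operatorname{Var}\Sigma=1/4\) and \(\E U^2=5/144\). To get the trapezoid, we cut the rhombus through its center perpendicularly to two sides and join one half to its mirror image. This preserves \(\E|\xi|^2\). The parallel sides are in the ratio \(1:2\) and at distance \(2/\sqrt3\), so \(|\bar\xi|=(2/\sqrt3)/18\) and \(\operatorname{Var}\Sigma=1/4-1/243\). With \(F=1/4\), we obtain
\[
\tau(\mathrm{rhombus})\leq\tau_0-\frac1{16}+\frac5{9216},\qquad\tau(\mathrm{trapezoid})\geq\tau_0-\frac1{16}+\frac1{972}.\qedhere
\]
\end{proof}

\section{Penetrable spheres}\label{main sec}
\subsection{Main results}

We define \(\kappa>0\) by \(\kappa+(d+1)\log\kappa=\mu\).

\begin{theorem}\label{main}
Let \(d\in\{2,3\}\). For every sufficiently large \(\mu\), there is a smooth positive periodic function \(\rho_\mu\) with the following properties.
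\begin{description}
\item[(a)] The symmetry group of \(\rho_\mu\) is that of the lattice \(b\cL\), where \(b=1+2/\kappa+O(\kappa^{-2})\). As \(\mu\to\infty\), \(\kappa^{-d-1}\rho_\mu(\cdot/\kappa)\to1_K/|K|\) in \(L^1_{\mathrm{loc}}\), where \(K\) is the Voronoi cell of \(2\cL\).
\item[(b)] Every stationary density \(\rho\) satisfies \(\bar\cF(\rho)\geq\bar\cF(\rho_\mu)\). Equality holds if and only if, almost surely, \(\rho\) agrees almost everywhere with an isometric copy of \(\rho_\mu\).
\end{description}
\end{theorem}

\begin{corollary}\label{gibbs}
Fix \(\mu\) as in Theorem \ref{main}. For each \(a>0\), let \(\eta_a\) be any stationary Strauss process. Then the random measures \(a\eta_a\) are tight for the vague topology as \(a\downarrow0\). Every limit in law is almost surely an isometric copy of \(\rho_\mu(x)dx\).
\end{corollary}

\begin{remark}
Theorem \ref{main} (b) covers periodic densities with arbitrary periods. It also covers finite volumes. The minimizers of \(\cF\) in \(\Lambda_L\) are uniformly bounded and Lipschitz there by \eqref{EL0}. Seen from a uniformly chosen point, they therefore converge along subsequences to stationary minimizers, that is, to copies of \(\rho_\mu\). Corollary \ref{gibbs} is a statement about the limit \(a\downarrow0\); we do not claim long-range order for a fixed \(a>0\).
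\end{remark}

For the proofs, we write \(\rho=\kappa u\) and \(V=w*u\). The free energy density is then \(\kappa\,\mathfrak e[u]\), where
\[
\mathfrak e[u]=u\big(\log(\kappa^{-d}u)-1\big)+\frac\kappa2u(V-2),
\]
and \eqref{EL0} becomes
\begin{equation}\label{EL}
u=\kappa^de^{-\kappa(V-1)}.
\end{equation}
For a solution, the mass \(m\) of a ball of diameter one satisfies \(m\leq\kappa^de^{-\kappa(m-1)}\). Hence \(V\leq C\).

We minimize the mean of \(\mathfrak e[u]\) over \(b\in[1,1+3/\kappa]\) and over all \(u\) invariant under the symmetry group of \(b\cL\). Let \(u_*\) be a minimizer and \(-p\) the minimum. We put
\[
\rho_\mu=\kappa u_*,\qquad\gamma_\kappa=\kappa/2-pv,\qquad\mathcal H(u)=\E\,\mathfrak e[u](0)+p.
\]
Unit masses spread uniformly on \(x+K/\kappa\), \(x\in(1+2/\kappa)\cL\), give
\begin{equation}\label{gamma}
\gamma_\kappa\leq d-1-\log|K|+O(1/\kappa).
\end{equation}
In the next three subsections, \(u\) is an arbitrary stationary solution of \eqref{EL}, and \(\kappa\) is large. The goal is a lower bound for \(\mathcal H(u)\).

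\subsection{Formation of clusters}

Given \(u\), we take a Poisson process on \(\R^d\times(0,\infty)\) with intensity \(u(x)dx\,dt\). We keep a point if no point within distance one has a smaller time \(t\). The kept positions form a packing \(X\), which is Mat\'ern's hard-core process. Given \(u\), its intensity is \(\int ue^{-tV}dt=u/V\), and its restrictions to sets at distance more than two are independent. Our form of the reduction to packings is the identity
\begin{equation}\label{key}
u(V-2)=u\,\frac{(V-1)^2}{V}-\frac uV.
\end{equation}
Since \(X\) has density at most \(1/v\), \eqref{key} for \(u_*\) and \eqref{gamma} give \(|\gamma_\kappa|\leq C\log\kappa\).

We extend \(X\) to a stationary saturated packing \(X'\), for instance greedily, using the color classes of a randomly shifted periodic coloring of unit cubes. We put
\begin{align*}
\nu_0&=\frac{u(V-1)^2}{2V}dx+\frac p\kappa\,\E\Big[\sum_{q\in X'}\big(D(q)+v1_{\{q\notin X\}}\big)\delta_q\,\Big|\,u\Big]\geq0,\\
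\nu&=\kappa\nu_0+\big(u(\log(\kappa^{-d}u)-1)-\gamma_\kappa u/V\big)dx.
\end{align*}
By \eqref{key} and Proposition \ref{kepler}, \(\M\nu=\mathcal H(u)\). The negative part of \(\nu-\kappa\nu_0\) has mass at most \(C\log\kappa\) in every unit ball.

We fix a small \(\delta>0\) and put \(R_1=2R_0+10\). The \emph{defect set} \(\cD\) consists of the points \(q\) for which no close packing \(Y\) satisfies, with \(B=B(q,3R_1)\),
\begin{equation}\label{clustered}
\Big|\int_{B(y,\delta)}u-1\Big|<\delta\ \ (y\in Y\cap B),\quad\int_{B\setminus(Y+B(0,\delta))}u<\delta,\quad\int_Bu|V-1|<\delta.
\end{equation}

\begin{lemma}\label{defect}
There are \(R_\delta\geq3R_1\) and \(c_\delta>0\), independent of \(u\) and \(\kappa\), such that \(\nu_0(B(q,R_\delta))\geq c_\delta\) for all \(q\in\cD\).
\end{lemma}

\begin{proof}
Otherwise there is a sequence of solutions with \(0\in\cD\) and \(\nu_0\to0\) vaguely. By Proposition \ref{kepler}, along a subsequence \(X\) converges in law to a random close packing \(Y\). Two sets that have nonzero periods and agree outside a ball are equal. So \(Y\cap B(0,r)\) is a function of \(Y\setminus B(0,r+3)\), and it is also independent of this set. Hence \(Y\) is deterministic, and \((u/V)dx\to\sum_{y\in Y}\delta_y\). By the Cauchy--Schwarz inequality, \(u-u/V\) and \(u|V-1|\) tend to zero in \(L^1_{\mathrm{loc}}\). Thus \eqref{clustered} eventually holds, which is a contradiction.
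\end{proof}

Let \(q\notin\cD\), and consider the ball \(B(q,3R_1-2)\). By \textbf{(G1)}, a point at distance at least \(4\delta\) from \(Y\) is within \(1-\delta\) of two points of \(Y\). So \eqref{EL} gives
\begin{equation}\label{tail0}
u\leq e^{-\kappa/2}\quad\text{outside }Y+B(0,4\delta).
\end{equation}
We fix a smooth radial function \(0\leq\chi\leq1\), equal to one on \(B(0,6)\) and supported in \(B(0,7)\). By \eqref{tail0} and the contraction principle, near each point of \(Y\) there is a unique \(x\) with
\begin{equation}\label{bary}
\int\chi(70(x'-x))\,(x'-x)\,u(x')\,dx'=0.
\end{equation}
We call these points \emph{sites}. They do not depend on the choice of \(Y\), and they inherit its bonds, tiles and types of stars. Let \(C_x\) be their Voronoi cells, and let \(f_x(z)=\kappa^{-d}(u1_{C_x})(x+z/\kappa)\). For a bond \(xy\), we put
\[
e_{xy}=\frac{y-x}{|y-x|},\qquad m_x=\int_{C_x}u,\qquad I_{xy}=\kappa\int_{C_x}u\;w*(u1_{C_y}).
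\]

By continuity, there is a ball \(B_{xy}=B_{yx}\) of diameter one, centered on the bond within \(C\delta\) of its midpoint, that contains the same mass \(m_{xy}\) from \(C_x\) and from \(C_y\). Any measurable translation covariant choice is allowed. We write its center as \(x+(1/2+s_{xy}/\kappa)e_{xy}\), so that \(|x-y|=1+(s_{xy}+s_{yx})/\kappa\). Any two points of this ball interact. With \eqref{clustered}, this gives
\begin{equation}\label{clique}
m_{xy}^2\leq I_{xy}/\kappa\leq C\delta.
\end{equation}

For a tile \(\Pi\) with \(\#\Pi\) vertices, let \(r_\Pi\) be the remainder in the first-order expansion of \(|\Pi|\) in the edge lengths at the regular unit tile. We define
\begin{gather*}
v_x=v\Big(1+\frac{2F}\kappa\sum_ys_{xy}\Big)+\sum_{\Pi\ni x}\frac{r_\Pi}{\#\Pi},\qquad E_x=\int_{C_x}\mathfrak e[u]+pv_x,\\
n_x=1+\int|z|f_x+\kappa(m_x-1)^2+\sum_y(|s_{xy}|+I_{xy}),\qquad N_x=\sum_{|y-x|\leq R_1}n_y.
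\end{gather*}
Note that \(n_x\leq C\kappa\).

\begin{lemma}\label{flux}
For the sites at distance more than \(R_1\) from \(\cD\), we have \(\nu(C_x)=E_x+\sum_yJ(x,y)\), with a transfer of range \(R_1\) such that \(|J(x,y)|\leq CN_x\).
\end{lemma}

\begin{proof}
By \eqref{key},
\[
\nu(C_x)-E_x=p\,\E\Big[\sum_{q\in X'\cap C_x}\Big(|\Omega_q|+\sum_{q'}j(q,q')\Big)-|C_x|\,\Big|\,u\Big]+p(|C_x|-v_x).
\]
For the last term, we divide \(|\Pi|\) among its vertices as follows. The constant term and \(r_\Pi\) are divided equally, and the term linear in \(s_{xy}\) goes to \(x\). By \textbf{(G2)}, the shares of \(x\) add up to \(v_x\). The volumes \(|C_x\cap\Pi|\) form a second division, which differs from the first by \(O(N_x/\kappa)\). This gives a transfer of the required size.

Let \(O_x\) be the union of the \(\Omega_q\) with \(q\in X'\cap C_x\). The expression in the expectation is the sum over \(y\) of the bounded antisymmetric terms
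\[
|O_x\cap C_y|-|O_y\cap C_x|+\sum_{q\in X'\cap C_x}\ \sum_{q'\in X'\cap C_y}j(q,q').
\]
The earliest Poisson point in a cell \(C_y\) has density \(u/m_y\). Its mean distance from \(y\) is at most \(Cn_y/\kappa\), and it is deleted with probability at most \(Cn_y/\kappa\). Suppose that, for all sites near \(x\), these points are kept and lie within \(1/100\) of the sites. This fails with probability at most \(CN_x/\kappa\). When it holds, \(X'\) has no other points there. By \textbf{(G2)} and Proposition \ref{kepler}, the above terms are then bounded by \(CN_x/\kappa\) plus \(C\) times the sum of the displacements. Since \(p\leq C\kappa\), the lemma follows.
\end{proof}

For \(\veps>0\), we call a site \(x\) \emph{regular} if
\[
n_x\leq C_0,\qquad\max_y|s_{xy}-1|\leq\veps,\qquad\|f_x-\alpha_01_{K_x}\|_{L^1}\leq\veps.
\]
Here \(K_x=\{z\mid z\cdot e_{xy}\leq1\text{ for all }y\}\), and \(C_0\) is a large constant depending only on \(d\).

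\begin{lemma}\label{regular}
For every \(\veps>0\), there is \(c_\veps>0\) with the following property. For any \(\vartheta>0\), if \(\delta\) is small and \(\kappa\) is large, then every site \(x\notin\cD\) satisfies
\[
E_x\geq c_\veps n_x1\{x\text{ is not regular}\}-\vartheta N_x.
\]
\end{lemma}

\begin{proof}
We put \(\vartheta_0=\delta^{1/4}+\kappa^{-1/4}\). By \eqref{tail0} and \(|s_{xy}|\leq C\delta\kappa\),
\begin{equation}\label{Ex}
E_x=\int f_x(\log f_x-1)+\frac\kappa2(m_x-1)^2+\sum_y\Big(\frac12I_{xy}+Fs_{xy}\Big)-\gamma_\kappa+O(\vartheta_0^2N_x).
\end{equation}
We claim that, with \(e=e_{xy}\) and \(s=s_{xy}\),
\begin{equation}\label{wall}
\int(z\cdot e-s)_+f_x\leq C\vartheta_0^2N_x.
\end{equation}
By \eqref{tail0}, we may restrict the integral to \(|z|\leq10\delta\kappa\).
\begin{itemize}
\item Outside \(B_{xy}\), we have \(z\cdot e-s\leq|z-se|^2/\kappa\leq C\delta(|z|+|s|)\).
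\item The part of \(B_{xy}\) with \(|z|\leq CN_x\) contributes at most \(C\sqrt\delta N_x\), by \eqref{clique}.
\item A point with \(|z|>CN_x\) interacts with mass at least \(1/2\) from some neighboring cell, by \textbf{(G1)} and Markov's inequality. So these points have mass at most \(2\sum_yI_{xy}/\kappa\) and contribute at most \(C\delta N_x\).
\end{itemize}
This proves \eqref{wall}.

By \eqref{bary}, \(\int zf_x\) is exponentially small. So \eqref{wall} gives
\[
\int|z\cdot e-s|f_x\leq m_xs+C\vartheta_0^2N_x.
\]
Up to an exponentially small error, the left side bounds both \(m_x|s|\) and \(\frac12\int|z\cdot e|f_x\). Also, the entropy in \eqref{Ex} is at least \(-C\log(2+\int|z|f_x)\). Therefore
\[
E_x':=E_x+\vartheta_0N_x\geq cn_x-C+\tfrac12\vartheta_0N_x.
\]

Consider a sequence with \(\vartheta_0\to0\) and \(\limsup E_x'/n_x\leq0\). Then eventually \(n_x\leq C_0\), which fixes \(C_0\), and \(\vartheta_0^2N_x\to0\). The entropies are bounded. Along a subsequence, the stars converge, \((s_{xy})_y\to s\), and \(f_x\to f\) weakly in \(L^1\). By \eqref{wall}, \(f\) is a probability density on \(K(s)\) with barycenter zero. By \eqref{gamma} and \eqref{Ex},
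\[
0\geq\limsup E_x'\geq G(s)+\int f\log(|K(s)|f).
\]
Both terms are nonnegative. So \(s=(1,\ldots,1)\), \(f=\alpha_01_K\) and \(E_x'\to0\). Moreover the entropies converge, and hence \(f_x\to f\) in \(L^1\). Thus \(x\) is eventually regular.

Consequently, as \(\vartheta_0\to0\), we have \(E_x'\geq-o(1)n_x\) for all sites and \(E_x'\geq c_\veps n_x\) for the irregular ones.
\end{proof}

\begin{proposition}\label{coarse}
For every small \(\veps>0\), there are \(\delta\), \(M\) and \(c_\veps>0\) such that the following holds for all large \(\kappa\). Let \(\cS\) be the set of sites at distance more than \(M\) from \(\cD\) and more than \(R_1\) from every irregular site. Then
\[
\mathcal H(u)\geq c_\veps\,\mathbb P\Big(0\notin\bigcup_{x\in\cS}C_x\Big)+\M\sum_{x\in\cS}E_x.
\]
\end{proposition}

\begin{proof}
For \(L\geq1\), we put
\[
\zeta_x=\min\{1,e^{(\dist(x,\cD)-M+R_1)/L}\}\quad\text{if }\dist(x,\cD)>R_\delta+2,
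\]
and \(\zeta_x=0\) otherwise. Let \(\zeta=\sum_x\zeta_x1_{C_x}\). By Lemma \ref{flux},
\[
\mathcal H(u)=\M[(1-\zeta)\nu]+\M\sum_x\zeta_xE_x+\frac12\M\sum_x\sum_y(\zeta_x-\zeta_y)J(x,y).
\]
Let \(P_0=\mathbb P(\dist(0,\cD)\leq1)\) and \(P_1=\M\sum_{x\text{ irregular}}\zeta_xn_x\). The \(2M\)-neighborhood of \(\cD\) has volume fraction at most \(CM^dP_0\). By Lemma \ref{defect}, the first term is at least \((c_\delta\kappa-CM^d\log\kappa)P_0\).

Within distance \(R_\delta+3R_1\) of \(\cD\), we have \(\zeta_xN_x\leq C_\delta e^{-M/L}\kappa\). Elsewhere, \(|\zeta_x-\zeta_y|\leq C\zeta_x/L\) for \(|x-y|\leq R_1\), and this difference vanishes if \(\dist(x,\cD)>M\). We apply Lemma \ref{regular} to the sites outside \(\cS\). Each of them is near \(\cD\) or near an irregular site, and regular sites have \(n_x\leq C_0\). We obtain
\begin{align*}
\mathcal H(u)-\M\sum_{x\in\cS}E_x\geq{}&(c_\veps-C/L-C\vartheta)P_1\\
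&+\big(c_\delta\kappa-C_\delta e^{-M/L}\kappa-CM^d\log\kappa\big)P_0.
\end{align*}
We choose \(L\) and \(\vartheta\), then \(\delta\), then \(M\), and finally \(\kappa\). The probability in the statement is at most \(CP_1+CM^dP_0\), which finishes the proof.
\end{proof}

We apply this to \(u_*\), for which \(\mathcal H=0\). If \(u_*\) had a defect or an irregular site, \(\cS\) would be empty by periodicity, and we would get \(\mathcal H>0\). So all sites are regular, for any given \(\veps\) and all large \(\kappa\).

Their cells have volume \(v+O(1/\kappa)\), so the sites form a single coset of \(b\cL\). This coset is invariant under the imposed space group, which is therefore its full symmetry group. After a translation, the sites of \(u_*\) are \(b\cL\). For \(u_*\) we choose the balls \(B_{xy}\) centered at the midpoints of the bonds. Then all \(s_{xy}\) equal one number \(s_*\), and
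\begin{equation}\label{ref}
b=1+2s_*/\kappa,\qquad s_*\to1,\qquad E_x=0\ \text{ for all }x.
\end{equation}
In particular, \(b\) lies in the interior of \([1,1+3/\kappa]\).

\subsection{Selection of the stacking}

From now on, \(o(1)\) denotes a quantity that tends to zero as \(\veps\to0\) and \(\kappa\to\infty\), uniformly in \(u\) and in the site. We call \(\chi f_x\) the \emph{core} of \(x\). The \emph{potential} of a core is \(\kappa\) times the convolution of \(w\) with the corresponding part of \(u\). Let \(W_{xy}(z)\) be the potential of the core of \(y\) at \(x+z/\kappa\).

For a bond \(xy\), we use the coordinates
\[
z=(s_{xy}+t/\kappa)e_{xy}+\xi,\qquad\xi\perp e_{xy},
\]
and the analogous coordinates \((t',\xi')\) at \(y\). Thus \(dt\,d\xi=\kappa\,dz\). Points of the two cores interact exactly when
\begin{equation}\label{kernel}
t+t'>\kappa^2-\kappa\sqrt{\kappa^2-|\xi-\xi'|^2}=\tfrac12|\xi-\xi'|^2+O(\kappa^{-2}).
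\end{equation}
On a core, \(B_{xy}\) is given by \(t>|\xi|^2+O(\kappa^{-2})\).

By \textbf{(G2)}, the sites near \(x\in\cS\) are within \(C\veps/\kappa\) of a close packing dilated by \(1+2/\kappa\). Neighboring Voronoi cells of this packing share a facet. So both ends of a bond determine the same set \(\Sigma_{xy}\) as in Section \ref{layer sec}.

\begin{lemma}\label{profile}
Let \(x\in\cS\) and \(\beta_x=e^{-\kappa(m_x-1)}\). Then \(f_x\leq e^{-c\kappa}\) for \(|z|\geq6\). For \(|z|\leq8\), we have
\begin{gather}
f_x=\beta_x\exp\Big(-\sum_yW_{xy}+O(e^{-c\kappa})\Big),\label{product}\\
|e^{-W_{xy}}-1_{\{t<0\}}|+|\nabla_{t,\xi}e^{-W_{xy}}|\leq Ce^{-c|t|},\qquad|\nabla^2_{t,\xi}W_{xy}|\leq C.\label{envelope}
\end{gather}
Moreover, \(\beta_x=|K(s_x)|^{-1}+O(1/\kappa)\), where \(s_x=(s_{xy})_y\). As \(\veps\to0\) and \(\kappa\to\infty\), the function \(f_x\) converges almost everywhere in the variables \((t,\xi)\) to \(\psi1_{\Sigma_{xy}}\), where \(\psi\) is the profile of Theorem \ref{layer}.
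\end{lemma}

\begin{proof}
Regularity gives \(\log\beta_x=O(\sqrt\kappa)\). By \textbf{(G1)}, a point with \(6\leq|z|\leq10\delta\kappa\) interacts with the whole of \(K_y\) for some neighbor \(y\). With \eqref{EL} and \eqref{tail0}, this proves the first claim, for \(x\) and for the sites near it. Then \eqref{product} follows from \eqref{EL}.

Since \(m_x\) is near one, \eqref{product} gives \(\beta_x\geq c\). By regularity and \(\int f_xW_{xy}\leq I_{xy}\leq C_0\), there is a point where \(f_x\) and all \(W_{xy}\) are at most \(C\). Hence \(\beta_x\leq C\) and \(f_x\leq C\). The same holds for the neighbors.

We fix \(y\). Let \(A_1(t)\) and \(A_2(t)\) be \(\kappa\) times the mass above height \(t\) of the cores of \(x\) and \(y\). They are nonincreasing and \(C\)-Lipschitz. By \eqref{kernel} and the choice of \(B_{xy}\),
\[
A_2(-t)-C\leq W_{xy}\leq A_2(-t),\qquad|A_1(0)-A_2(0)|\leq C.
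\]
The set \(\{z\cdot e_{xy}\geq0.9\}\) has mass at least \(c\), and \(I_{xy}\leq C_0\). So \(W_{xy}\leq C\) on \(\{z\cdot e_{xy}\leq0.9\}\). The same is true for the other neighbors, whose potentials are therefore bounded on \(\{|\xi|\leq1/5,\ |t|\leq\kappa/5\}\).

We put \(a_1(t)=e^{-A_2(-t)}\) and \(a_2(t)=e^{-A_1(t)}\). By \eqref{product}, \(-A_1'(t)\leq Ca_1(t)\) for all \(t\), and \(-A_1'(t)\geq ca_1(t)\) for \(|t|\leq\kappa/5\). With the analogous bounds at \(y\), we get
\[
ca_1a_2\leq-a_1'\leq Ca_1a_2,\qquad ca_1a_2\leq a_2'\leq Ca_1a_2\qquad(|t|\leq\kappa/5).
\]
Hence \(a_1+Ca_2\) is nondecreasing for a suitable \(C\). As \(a_1(-\kappa/5)\geq c\) and \(a_1(0)\), \(a_2(0)\) are comparable, both are at least \(c\).

It follows that \(a_1(t)\leq e^{-ct}\) for \(0\leq t\leq\kappa/5\), and by monotonicity for \(t\leq10\kappa\). Thus \(A_1(t)\leq Ce^{-ct}\) for \(t\geq0\), and likewise for \(A_2\). This proves the first bound in \eqref{envelope}. The others follow by differentiating the integral of the core of \(y\) over the region \eqref{kernel}. For the second derivatives we use \(|\partial_{t'}f_y|\leq C\), which comes from \eqref{EL} and the boundedness of the cores.

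Integrating \eqref{product} gives the value of \(\beta_x\). By \eqref{envelope}, \(W_{xy}\) and \(W_{yx}\) converge locally uniformly along subsequences. The product of the remaining factors in \eqref{product} tends to \(\alpha_01_{\Sigma_{xy}}(\xi)\) almost everywhere. By dominated convergence, the limits of \(f_x\) and \(f_y\) satisfy \textbf{(L)}. Theorem \ref{layer} (a) identifies them.
\end{proof}

For \(u_*\), this lemma, \eqref{Ex} and \eqref{ref} show that \(\gamma_\kappa=O(1)\).

\begin{lemma}\label{stack}
There is a number \(c_\kappa^0\), independent of \(u\) and \(x\), such that every \(x\in\cS\) satisfies
\[
E_x=c_\kappa^0+G(s_x)+\frac1{2\kappa}\sum_y\tau(\Sigma_{xy})+o(1/\kappa).
\]
\end{lemma}

\begin{proof}
Let \(Z=\int\chi\prod_ye^{-W_{xy}}dz\) and \(l=\log\beta_x=\log\alpha_0+o(1)\). We have \(m_x=1-l/\kappa\). Up to exponentially small errors, \eqref{product} gives \(m_x=\beta_xZ\) and \(\int f_x\log f_x=m_xl-\sum_yI_{xy}\). Hence
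\[
\int_{C_x}\mathfrak e[u]=-\frac\kappa2-1-\frac{l^2}{2\kappa}-\log Z-\frac12\sum_yI_{xy}+O(\kappa^{-2}).
\]
We write each factor of \(Z\) as \(1_{\{t<0\}}\) plus an error, and expand the product. By \eqref{envelope}, the terms with two or more errors contribute \(O(\kappa^{-2})\). The directions \(e_{xy}\) differ from an exact star by \(O(\veps/\kappa)\). So Lemma \ref{profile} and dominated convergence give
\[
\log Z=\log|K(s_x)|+\frac1\kappa\sum_y\int_{\R\times\Sigma_{xy}}(\psi-\alpha_01_{\{t<0\}})+o(1/\kappa)
\]
and \(\kappa I_{xy}=\int\psi\,k\psi+o(1)\).

Finally, \(pv_x-F\sum_ys_{xy}\) is independent of \(x\) up to \(O(\veps/\kappa)\), because both stars have the same numbers of tiles of each kind. We conclude by Theorem \ref{layer} (a).
\end{proof}

\subsection{Comparison with a deformed crystal}

The error in Lemma \ref{stack} does not vanish for the crystal, so this lemma cannot give exact periodicity. We now derive an estimate whose errors are quadratic in the deviation from \(u_*\).

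A site is \emph{deep} if all sites within distance \(30\) belong to \(\cS\) and have the star of \(\cL\). We put
\[
\sigma_{xy}=s_{xy}-s_*,\qquad\sigma_x=(\sigma_{xy})_y,\qquad\eta_x=\max_{|y-x|\leq10}|\sigma_y|=o(1).
\]
Let \(\sigma_x^\perp\) be the component of \(\sigma_x\) orthogonal to the translations \((z_0\cdot e)_e\). By \textbf{(G2)}, the sites around a deep site \(x\) can be labeled by \(b\cL\), with displacements \(O(\eta_x/\kappa)\) after an isometry.

Let \(g_x\) be the isometry that sends the label of \(x\) to \(x\) and fits the neighbors best in least squares. Let \(g_{xy}=g_{yx}\) send the midpoint of the labeled bond to the center of \(B_{xy}\) and its direction to that of \(xy\), and subject to this fit the neighbors of \(x\) and \(y\) best. These isometries are smooth functions of the \emph{parameters}, by which we mean the positions and the numbers \(s_{xy}\). Near \(x\) they differ from one another by \(O(\eta_x/\kappa)\).

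Let \(\omega_{xy}\) be the core of \(u_*\circ g_{xy}^{-1}\) that lies near \(x\), and let \(m_*\) be its mass. Let \(W^*_{xy}\) be the potential of \(\omega_{yx}\). Let \(W^0_{xy}\) be the potential of the core of \(u_*\circ g_x^{-1}\) that lies near \(y\). With \(\chi_x=\chi(\kappa(\cdot-x))\), we define
\begin{gather*}
Z_x=\int\chi\prod_ye^{-W^*_{xy}}\,dz,\qquad\theta_x=\frac{\chi(8(\cdot-x))}{\sum_y\chi(8(\cdot-y))},\\
\log\bar u=\sum_x\theta_x\log(u_*\circ g_x^{-1})+\sum_x\chi_x\Big(\log\frac{Z_*}{Z_x}+\sum_y(W^0_{xy}-W^*_{xy})\Big),
\end{gather*}
where \(Z_*\) is the value of \(Z_x\) for the crystal. By the symmetry of \(u_*\), the function \(\bar u\) does not depend on the labeling. It is a copy of \(u_*\) when \(\sigma=0\).

The function \(\bar u\) is exponentially small outside the balls \(B(x,6/\kappa)\). By \eqref{EL}, each derivative of \(\log u_*\) is bounded by a power of \(\kappa\). We call a function of the parameters \emph{negligible} if its \(C^2\) norm is \(O(e^{-c\kappa})\). Thus all contributions of \(\bar u\) from outside these balls are negligible, and the core of \(\bar u\) at \(x\) is
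\begin{equation}\label{ansatz}
\bar\omega_x=\chi\,\frac{m_*}{Z_x}\prod_ye^{-W^*_{xy}}+\text{negligible}.
\end{equation}

In the coordinates of the bond, \(W^*_{xy}\) is the potential of the crystal and satisfies \eqref{envelope}. So \(\bar\omega_x\) has the same limit profiles as \(f_x\), and \(m_*/Z_x=\beta_x+O(1/\kappa)\). By dominated convergence,
\begin{equation}\label{Hsmall}
H_x:=\int\theta_x\,h(u|\bar u)=o(1/\kappa).
\end{equation}

The cores \(\bar\omega_x\) and \(\omega_{xy}\) share the factor \(e^{-W^*_{xy}}\). Their other factors differ by isometries that move \(z\) by \(O(\eta_x)\). By \eqref{envelope}, the gradient of such a factor has a bounded integral. Unless it belongs to the opposite facet, it also has a bounded integral over each hyperplane \(\{t=\text{const}\}\). Hence
\begin{equation}\label{section}
\int|\bar\omega_x-\omega_{xy}|\,dz\leq C\eta_x,\qquad\int|\bar\omega_x-\omega_{xy}|\,d\xi\leq C\eta_xe^{-ct_+}\quad(t\geq-\kappa).
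\end{equation}
The same holds at \(y\). So the potential \(\bar W_{xy}\) of \(\bar\omega_y\) satisfies
\begin{equation}\label{potential}
|\bar W_{xy}-W^*_{xy}|\leq C\eta_x(1+t_+)e^{-ct_-}.
\end{equation}

We write \(A_x\succeq A_x'\) if \(A_x\geq A_x'+\sum_yJ(x,y)\) for all deep \(x\), where \(J=o(1/\kappa)\) is translation covariant, has range \(10\), and is antisymmetric on pairs of deep sites. We put \(\bar E_x=\int\theta_x\mathfrak e[\bar u]+pv_x\). The next two lemmas estimate \(\bar E_x\) and \(E_x-\bar E_x\).

\begin{lemma}\label{elastic}
We have \(s_*=1+O(1/\kappa)\) and
\[
\bar E_x\succeq c|\sigma_x^\perp|^2-o(1)|\sigma_x|^2-C\eta_x^2/\kappa.
\]
\end{lemma}

\begin{proof}
Let \(I(\cdot,\cdot)\) be the integral of one core against the potential of another. By \eqref{ansatz}, up to negligible terms and a constant, \(\int\theta_x\mathfrak e[\bar u]\) equals
\[
-m_*\log Z_x+\sum_y\Big(\frac12I(\bar\omega_x,\bar\omega_y)-I(\bar\omega_x,\omega_{yx})\Big).
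\]
Twice the summand equals
\[
-I(\omega_{xy},\omega_{yx})+I(\bar\omega_x-\omega_{xy},\bar\omega_y-\omega_{yx})+\big(I(\omega_{xy},\bar\omega_y)-I(\bar\omega_x,\omega_{yx})\big).
\]
The first term is constant. By \eqref{section} and \eqref{potential}, the second is \(O(\eta_x^2/\kappa)\), and the third is antisymmetric and \(O(\eta_x/\kappa)\). So it suffices to study
\[
\mathcal E_x=-m_*\log Z_x+pv_x+\text{constant}+\text{negligible},
\]
which vanishes for the crystal by \eqref{ref}.

\emph{(Second order)} In the frame \(g_x\), the factor \(\phi_e=e^{-W^*_{xy}}\) is obtained from that of the crystal by the translation \(\sigma_{xy}e\), followed by a rotation through an angle \(O(\eta_x/\kappa)\). All second derivatives of \(Z_x\) in these translations and rotations are bounded. If the derivatives fall on different factors, this follows from \eqref{envelope}. If both fall on one factor, we integrate by parts to move one of them to the others.

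By \eqref{envelope}, \(-\partial_e\phi_e\) is an approximate Dirac mass on the plane of the facet, and \(\nabla\phi_e=e\,\partial_e\phi_e+O(e^{-c|t|})\). For adjacent facets, \(e\cdot e'=1/2\). Hence the mixed derivative of \(Z_x\) in \(\sigma_e\) and \(\sigma_{e'}\) is \(2\ell/\sqrt3+o(1)\) for adjacent facets and \(o(1)\) otherwise. Here \(\ell=1\) for \(d=2\), and \(\ell=\sqrt{3/2}\) is the edge length for \(d=3\). Integration by parts gives the diagonal entries, and the Hessian of \(Z_x\) in \(\sigma_x\) is
\[
\frac{2\ell}{\sqrt3}\big(\mathsf A-(d-1)\big)+o(1).
\]
The matrix \(\mathsf A\) is the adjacency matrix of the hexagon or of the cuboctahedron. Its eigenvalues are \(2,1,-1,-2\) or \(4,2,0,-2\). The largest belongs to the constants, and the eigenspace of the second consists of the translations.

The gradient of \(Z_x\) is a constant vector up to \(o(1)\). In the direction \((1,\ldots,1)\), the second derivative of \(-\log Z_x\) is \(d+o(1)\). So the limit Hessian of \(-\log Z_x\) is nonnegative, and its kernel consists of the translations.

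By \textbf{(G2)}, we can express the angles through the nearby numbers \(\sigma_{yy'}\), with derivatives \(O(1/\kappa)\). The first and second derivatives of \(pv_x-F\sum_y\sigma_{xy}\) are also \(O(1/\kappa)\). Taylor's formula now gives
\[
\mathcal E_x\geq L_x+c|\sigma_x^\perp|^2-o(1)|\sigma_x|^2-C\eta_x^2/\kappa,\qquad L_x=\sum_{yy'}c_{x,yy'}\sigma_{yy'},
\]
where the sum is over directed bonds. The coefficients are
\[
c_{x,yy'}=(F-F_*)1_{\{y=x\}}+O(1/\kappa),
\]
where \(F_*\) is the value of \(m_*\partial_{\sigma_e}\log Z_x\) for the crystal.

\emph{(First order)} The last inequality holds for every labeling. Averaging over the point group, we may assume that the coefficients are invariant under the symmetries of the lattice. These act transitively on directed bonds. Hence \(\sum_xc_{x,yy'}=k_d^{-1}\sum_{yy'}c_{x,yy'}\).

The last sum is the derivative of \(\bar E_x\) along the dilations \(\sigma\equiv\text{const}\). Along this family, \(\bar u\) is admissible in the definition of \(u_*\), so \(\bar E_x\geq0\), with equality at \(\sigma=0\). Therefore both sums vanish. It follows that \(F_*=F+O(1/\kappa)\), that all coefficients are \(O(1/\kappa)\), and that
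\[
L_x=\sum_y\Big(\sum_{y'}c_{x,yy'}\sigma_{yy'}-\sum_{x'}c_{y,xx'}\sigma_{xx'}\Big)\succeq0.
\]
Finally, for the crystal we integrate \(\operatorname{div}(z\chi\prod_e\phi_e)\) and use \eqref{envelope}. This gives \(dm_*=k_dF_*s_*+O(1/\kappa)\), and so \(s_*=1+O(1/\kappa)\).
\end{proof}

\begin{lemma}\label{coercive}
With \(\tilde H_x=\sum_{|y-x|\leq5}H_y\), we have
\[
E_x\succeq\bar E_x+cH_x-o(1)\tilde H_x-C\eta_x^2/\kappa.
\]
Moreover, \(|\sigma_x|\leq C(|\sigma_x^\perp|+H_x^{1/2}+\eta_x/\kappa)\) for every deep site \(x\).
\end{lemma}

\begin{proof}
Replacing \(1_{C_x}\) by \(\theta_x\) changes \(E_x\) by an exponentially small transfer. We put \(g=u-\bar u\) and \(\mathcal R=\log(\kappa^{-d}\bar u)+\kappa(w*\bar u-1)\). Then
\[
\mathfrak e[u]-\mathfrak e[\bar u]=h(u|\bar u)+\mathcal Rg+\frac\kappa2g\,(w*g)+\frac\kappa2\big(\bar u\,(w*g)-g\,(w*\bar u)\big).
\]
We integrate this against \(\theta_x\). After inserting \(\sum_y\theta_y=1\), the last term becomes a transfer. It is \(o(1/\kappa)\), because \(u\) and \(\bar u\) have the same limit profiles. We shall use
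\begin{equation}\label{hell}
|g|\leq(\sqrt u+\sqrt{\bar u})\,h(u|\bar u)^{1/2}.
\end{equation}
In particular, the \(L^1\) norm of \(g\) on \(B(x,2)\) is at most \(C\tilde H_x^{1/2}\). Outside the balls \(B(y,6/\kappa)\), it is at most \(e^{-c\kappa}\tilde H_x^{1/2}\).

\emph{(The residual)} The function \(\mathcal R\) vanishes for the crystal, so \(|\mathcal R|\leq\kappa^C\eta_x\) on the support of \(\theta_x\). On \(B(x,6/\kappa)\), equation \eqref{EL} for \(u_*\circ g_x^{-1}\) and \eqref{ansatz} give
\[
\mathcal R=\log(Z_*/Z_x)+\sum_y(\bar W_{xy}-W^*_{xy})+O(e^{-c\kappa}\eta_x).
\]
Let \(m'=\int\chi_xg\). By \eqref{potential}, \eqref{hell} and the Cauchy--Schwarz inequality,
\begin{equation}\label{residual}
\Big|\int\theta_x\mathcal Rg\Big|\leq C\eta_x|m'|+C\eta_x(H_x/\kappa)^{1/2}.
\end{equation}

\emph{(The quadratic term)} With \(Q_{xy}=\kappa\int\chi_xg\;w*(\chi_yg)\), we have
\begin{equation}\label{quadratic}
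\frac\kappa2\int\theta_xg\,(w*g)=\frac\kappa2m'^2+\frac12\sum_yQ_{xy}+O(e^{-c\kappa}\tilde H_x).
\end{equation}
We divide \(B(x,7/\kappa)\) according to the bond whose coordinate \(t\) is largest. Let \(H_{xy}\) be the part of \(H_x\) that comes from the piece of \(xy\), so that \(\sum_yH_{xy}\leq H_x\).

In the variables \((t,\xi)\), we write \(\kappa^{-d}\chi_xg=q_1g_1\), where
\[
g_1=\operatorname{sign}(g)\big(2\kappa^{-d}h(u|\bar u)\big)^{1/2}1_{\{|z|<7\}}.
\]
Where \(g=0\), we define \(q_1\) by continuity. We define \(q_2\) and \(g_2\) at \(y\) in the same way. Then \(\|g_1\|^2\leq2\kappa H_x\). By \eqref{hell} and Lemma \ref{profile}, \(0\leq q_i\leq Ce^{-ct_+}\), and \(q_i\to\sqrt\psi1_{\Sigma_{xy}}\) almost everywhere. The indicator function of the piece of \(xy\) tends to one almost everywhere on \(\R\times\Sigma_{xy}\).

Let \(g_i'\) be the restriction of \(g_i\) to the part of its piece that lies in \(\R\times\Sigma_{xy}\). Dominated convergence of the kernels in the Hilbert--Schmidt norm gives
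\[
\kappa Q_{xy}=\int\sqrt\psi g_1'\,k(\sqrt\psi g_2')+o(1)\kappa\tilde H_x.
\]
The ball \(B_{xy}\) contains equal masses of \(u\) from \(C_x\) and \(C_y\). By reflection symmetry, it contains equal masses of \(\omega_{xy}\) and \(\omega_{yx}\). By \eqref{section}, the two masses of \(\bar u\) in it therefore differ by \(O(\eta_x/\kappa)\). Hence
\[
\int_{t>|\xi|^2}\sqrt\psi(g_1'-g_2')=O(\eta_x)+o(1)(\kappa\tilde H_x)^{1/2}.
\]
Theorem \ref{layer} (b) now yields
\[
Q_{xy}\geq-(1-c_1)(H_{xy}+H_{yx})-o(1)\tilde H_x-C\eta_x^2/\kappa.
\]
The difference \(H_{xy}-H_{yx}\) is antisymmetric, and it is \(o(1/\kappa)\) by \eqref{Hsmall}. So
\[
H_x+\frac12\sum_yQ_{xy}\succeq c_1H_x-o(1)\tilde H_x-C\eta_x^2/\kappa.
\]
The terms \(\kappa m'^2/2\) and \(c_1H_x/2\) absorb \eqref{residual} at a cost \(C\eta_x^2/\kappa\). With \eqref{quadratic}, this proves the first claim.

\emph{(Translations)} By \eqref{bary} and \eqref{hell},
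\[
\Big|\int z\,\bar\omega_x\Big|\leq CH_x^{1/2}+e^{-c\kappa}\eta_x.
\]
Up to \(O(\eta_x/\kappa)\), this integral is a Lipschitz function of \(\sigma_x\). If \(\sigma_{xy}=z_0\cdot e\), the function equals \(m_*z_0+O(|z_0|/\kappa)\), because the derivatives of \(\phi_e\) in \(\xi\) have integral \(O(1/\kappa)\). This proves the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main} (a)]
The function \(u_*\) is smooth and positive by \eqref{EL}. It has all symmetries of \(b\cL\). It has no others, since a symmetry must preserve the sites. The asymptotic statements follow from \eqref{ref} and Lemmas \ref{profile} and \ref{elastic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (b)]
First let \(u\) be a stationary solution of \eqref{EL}. For the crystal, \(E_x=0\) and \(G(s_x)=d(s_*-1-\log s_*)=O(\kappa^{-2})\). This determines \(c_\kappa^0\) in Lemma \ref{stack} up to \(o(1/\kappa)\). By \eqref{mink} and Theorem \ref{layer} (c), we obtain
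\begin{equation}\label{hcp}
E_x\geq\frac c\kappa1\{x\text{ has the hcp star}\}-o(1/\kappa)\qquad(x\in\cS).
\end{equation}

Let \(P_2\) be the probability in Proposition \ref{coarse}, and let \(P_3\) be the intensity of the sites of \(\cS\) with the hcp star. The sites that are not deep have intensity at most \(C(P_2+P_3)\). For deep sites, Lemmas \ref{elastic} and \ref{coercive} give
\[
E_x\succeq c(|\sigma_x|^2+H_x)-\sum_{|y-x|\leq10}\big(o(1)H_y+C|\sigma_y|^2/\kappa\big).
\]
We sum this over the deep sites. Transfers between deep sites cancel, and the errors with \(y\) deep are absorbed by the first term. Each remaining transfer or error is \(o(1/\kappa)\), by \eqref{Hsmall} and \(\sigma_y=o(1)\). We use \eqref{hcp} for the other sites of \(\cS\). Proposition \ref{coarse} then gives
\[
\mathcal H(u)\geq\big(c_\veps-o(1/\kappa)\big)P_2+\frac{c-o(1)}\kappa P_3+\frac c2\,\M\sum_{x\text{ deep}}(|\sigma_x|^2+H_x).
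\]

We fix \(\veps\) small and then take \(\kappa\) large. It follows that \(\mathcal H(u)\geq0\). If \(\mathcal H(u)=0\), then almost surely there are no defects, all sites are deep, \(\sigma=0\), and \(u=\bar u\). By \textbf{(G2)}, the sites then form an exact copy of \(b\cL\), and \(u\) is an isometric copy of \(u_*\).

Now let \(\rho\) be any stationary density with \(\bar\cF(\rho)<\infty\). Some realization satisfies \(\cF(\rho1_{\Lambda_L})\leq L^d\bar\cF(\rho)\). We repeat it with period \(L+1\). A minimizer with this period solves \eqref{EL0}, so the first part gives
\[
L^d\bar\cF(\rho)\geq(L+1)^d\bar\cF(\rho_\mu).
\]
Letting \(L\to\infty\), we get \(\bar\cF(\rho)\geq\bar\cF(\rho_\mu)\). If equality holds, \(\rho\) solves \eqref{EL0} by \eqref{descent}, and the first part identifies it. The converse is clear.
\end{proof}

\subsection{Proof of Corollary \ref{gibbs}}

\begin{proof}[Proof of Corollary \ref{gibbs}]
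By stochastic domination, the measures \(a\eta_a\) are tight, and every limit has a stationary density \(\rho\leq e^\mu\). Let \(\Lambda=\Lambda_L\). Let \(P_a\) be the law of \(\eta_a\) in \(\Lambda\), and let \(U\) be the energy of the pairs inside \(\Lambda\).

Given the outside, the conditional law in \(\Lambda\) minimizes the sum of the relative entropy \(\operatorname{Ent}(\cdot|\pi_\Lambda)\) and the mean of \(U_\Lambda\). We compare it with the Poisson process of intensity \(a^{-1}\rho_\mu1_{\Lambda_{L-2}}\), which does not interact with the outside. Since \(U\leq U_\Lambda\) and the relative entropy is convex, we get
\begin{equation}\label{variational}
a\operatorname{Ent}(P_a|\pi_\Lambda)+a\,\E U\leq\cF(\rho_\mu1_{\Lambda_{L-2}})+e^\mu|\Lambda|.
\end{equation}

For \(\varphi_1=0\) and \(\varphi_2,\ldots,\varphi_n\in C_c(\Lambda)\), we put
\[
\Phi(m)=\max_i\Big(\int\varphi_i\,dm-e^\mu\int(e^{\varphi_i}-1)\,dx\Big).
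\]
The Laplace functional of the Poisson process gives \(\int e^{\Phi(a\eta)/a}d\pi_\Lambda\leq n\). By the entropy inequality,
\[
a\operatorname{Ent}(P_a|\pi_\Lambda)\geq\E\Phi(a\eta_a)-a\log n.
\]
We let \(a\downarrow0\) along the subsequence, and then let the \(\varphi_i\) exhaust a countable dense set. This yields
\[
\liminf a\operatorname{Ent}(P_a|\pi_\Lambda)\geq\E\int_\Lambda h(\rho|e^\mu).
\]

Moreover, \(aU\) differs from the quadratic term of \(\cF\) at \(a\eta_a1_\Lambda\) by \(a^2\eta_a(\Lambda)/2\), whose mean tends to zero. This quadratic term is lower semicontinuous. So \eqref{variational} gives \(\E\cF(\rho1_{\Lambda_L})\leq\cF(\rho_\mu1_{\Lambda_{L-2}})\). Dividing by \(L^d\) and letting \(L\to\infty\), we obtain \(\bar\cF(\rho)\leq\bar\cF(\rho_\mu)\). Theorem \ref{main} (b) completes the proof.
\end{proof}

\end{document}
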